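\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\eps}{\varepsilon}
\newcommand{\tom}{\tilde\omega}
\newcommand{\norm}[1]{\Vert #1\Vert}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Ric}{Ric}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\textup{(\roman{enumi})}}
\renewcommand{\labelenumi}{\theenumi}

\title[Desingularising $T^7/\ZZ_2^3$]{Compact 7-manifolds of holonomy $G_2$
desingularising the orbifold $T^7/\ZZ_2^3$ without shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

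\begin{document}

\begin{abstract}
We prove that the flat orbifold $T^7/\ZZ_2^3$ defined by sign changes alone is a
Gromov--Hausdorff limit of compact simply-connected 7-manifolds with holonomy
$G_2$, of at least two topological types. This orbifold has 128 points at which
seven families of $A_1$ singularities meet, and to our knowledge no
desingularisation was previously known. The main analytic step shows that
nowhere-vanishing harmonic 1-forms on the real locus of a Calabi--Yau 3-fold
modulo an involution persist on its crepant resolution.
\end{abstract}

\maketitle

\section{Introduction}

Joyce \cite{J96,J00} obtained the first compact manifolds with holonomy $G_2$ by
desingularising flat orbifolds $T^7/\Gamma$. In his best known example
$\Gamma\cong\ZZ_2^3$ acts by changes of sign composed with shifts by half a
period. The shifts serve to keep the fixed point sets of different elements
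apart. If they are left out, one obtains the quotient $O$ of a rectangular torus
by the group of all diagonal matrices in $G_2$. This orbifold is a common model
in the study of M-theory compactifications, see for example \cite{DP}. Each of
the seven involutions fixes sixteen 3-tori, these tori intersect along circles,
and all seven families meet at 128 points modelled on the cone $\RR^7/\ZZ_2^3$.

The existing gluing theorems do not cover such points. The local models in
\cite{J00} are built from products of a Euclidean space and a Calabi--Yau
2-fold or 3-fold, whereas $\RR^7/\ZZ_2^3$ has no Euclidean factor. The
construction of Joyce and Karigiannis \cite{JK}, and its extension by Majewski
\cite{Maj}, deal with singularities along submanifolds of codimension four. To
our knowledge, it has remained open whether $O$, or any other orbifold with this
singularity, is a limit of smooth $G_2$-manifolds.

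In this paper we show that $O$ is such a limit, for every choice of its seven
radii. The precise statement is Theorem~\ref{main}. The approximating manifolds
are simply-connected, have holonomy exactly $G_2$, and can be chosen to have
Betti numbers $(b^2,b^3)=(2,85)$ or $(2,101)$.

We remove the singularities of the three generators of $\ZZ_2^3$ one after
another, at three separate scales. The first two steps produce a Calabi--Yau
3-fold $X$ of the type studied by Borcea \cite{Bor} and Voisin \cite{Voi}, and
the third generator acts on $S^1\times X$. Resolving in stages, with a
torsion-free structure at each intermediate stage, is a technique of Kovalev and
Nordstr\"om \cite[\S4]{KN} and of \cite[\S7]{JK}. There the singular sets treated
at different stages are disjoint. Here they are not, and each step changes the
topology of the singular set that remains.

The last step is an application of \cite{JK}. It needs a nowhere-vanishing
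harmonic 1-form on the real locus of $X$, for the metric induced by the
Ricci-flat metric of $X$. The difficulty of checking this condition is discussed
in \cite[\S7.5]{JK}. Chiu, Platt and Spicer \cite{CPS} recently verified it for
collapsing metrics on Lefschetz K3 fibrations with no real critical points. Our
metrics do not collapse, and we need a different argument. It is given in
\S\ref{harmsec}, where we prove Theorem~\ref{persist}: the existence of such a
form is inherited by the crepant resolution of a curve of $A_1$ singularities.
The real locus of the resolution has thin necks, on which we do not control the
whole harmonic form. We show instead, by the maximum principle, that its
component along the singular curve stays positive.

In \S\ref{exsec} we smooth a Kummer surface so that both of its real loci consist
of tori, on which non-zero harmonic 1-forms have no zeros. This allows us to
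apply Theorem~\ref{persist} and to desingularise $O$. The topology of the
resulting manifolds is computed in \S\ref{topsec}.

\section{Preliminaries}

\subsection{$G_2$-manifolds and real Calabi--Yau 3-folds}

A \emph{$G_2$-structure} on a 7-manifold is a 3-form equivalent at each point to
\[
\varphi_0=dx^{123}+dx^{145}+dx^{167}+dx^{246}-dx^{257}-dx^{347}-dx^{356}.
\]
It determines a metric, and is \emph{torsion-free} if it is parallel for that
metric. The metric is then Ricci-flat, with holonomy contained in $G_2$.

A \emph{Calabi--Yau structure} on a compact connected complex 3-fold $X$ consists
of a K\"ahler form $\omega$ and a holomorphic 3-form $\Omega$ with
$\omega^3=\frac{3i}{4}\Omega\wedge\bar\Omega$. We allow the holonomy to be a
proper subgroup of $SU(3)$. A \emph{real structure} is an anti-holomorphic
involution $\sigma$ with $\sigma^*\omega=-\omega$ and
$\sigma^*\Omega=\bar\Omega$. Its fixed set, the \emph{real locus}, is special
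Lagrangian and hence orientable. The form
\begin{equation}\label{product}
\varphi=dx_1\wedge\omega+\re\Omega
\end{equation}
is a torsion-free $G_2$-structure on $S^1\times X$. It is preserved by the
involution $(x_1,p)\mapsto(-x_1,\sigma(p))$, whose fixed set is two copies of the
real locus.

\begin{thm}[{\cite[Theorem 1.1]{JK}}]\label{JKthm}
Let $\varphi$ be a torsion-free $G_2$-structure on a compact manifold $M$,
preserved by a non-trivial involution $\gamma$ with non-empty fixed set $A$.
Suppose that $A$ carries a nowhere-vanishing harmonic 1-form. Then there is a
resolution $\pi:N\to M/\langle\gamma\rangle$ with
\[
\pi_1(N)\cong\pi_1(M/\langle\gamma\rangle),\qquad
b^k(N)=b^k(M/\langle\gamma\rangle)+b^{k-2}(A),
\]
and a family of torsion-free $G_2$-structures on $N$ converging to $\pi^*\varphi$
in $C^0$ away from $\pi^{-1}(A)$. Their holonomy is $G_2$ if and only if
$\pi_1(N)$ is finite.
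\end{thm}

\subsection{The Eguchi--Hanson space and its real locus}

We write $dd^c=\frac i2\partial\bar\partial$, and $\Delta$ for the trace of the
second covariant derivative. Let $V$ be the blow-up of $\CC^2/\{\pm1\}$ at the
origin. Let $\zeta\in\CC^2$ be the standard coordinate and $r=|\zeta|$. For $t>0$
the Eguchi--Hanson metric on $V$ has K\"ahler form $dd^c\Phi_t(r^2)$, where
\[
\Phi_t(u)=\sqrt{u^2+t^4}+t^2\log u-t^2\log\bigl(\sqrt{u^2+t^4}+t^2\bigr)
\]
(see \cite[\S2.5]{JK}). Its volume form is that of the flat metric. The function
$\Phi_t(u)-t^2\log u$ is a smooth function of $u^2$, and for $u\ge t^2/4$ the
$k$-th derivative of $\Phi_t(u)-u$ is bounded by $C_kt^4u^{-1-k}$.

Put $\rho_0=(r^4+t^4)^{1/4}$. The radial part of the metric is
$r^2\rho_0^{-2}dr^2$, from which one finds $\Delta\rho_0^2=8$ and
$|d\rho_0^2|^2\le4\rho_0^2$. Hence
\begin{equation}\label{barV}
\Delta\rho_0^{1/4}\ge\tfrac12\rho_0^{-7/4}\quad\text{on }V.
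\end{equation}

The fixed set $V_\RR$ of complex conjugation is a cylinder, which joins the cones
$\RR^2/\{\pm1\}$ and $i\RR^2/\{\pm1\}$. Write $r^2=t^2|\sinh\tau|$, with $\tau$
positive on the first cone and negative on the second. Then
$\rho_0^2=t^2\cosh\tau$, and the induced metric is
$\rho_0^2(\frac14d\tau^2+d\vartheta^2)$ with $\vartheta\in\RR/\pi\ZZ$. Since
$(\cosh^b\tau)''\ge b^2\cosh^b\tau$ for $0<b\le1$, we obtain
\begin{equation}\label{barR}
\Delta\rho_0^{1/4}\ge\tfrac1{16}\rho_0^{-7/4}\quad\text{on }V_\RR.
\end{equation}

\subsection{Convergence of Ricci-flat metrics}

We shall use the following special case of a theorem of Rong and Zhang.

\begin{thm}[{\cite[Theorem 1.4]{RZ}}]\label{RZthm}
Let $\{S_\eps\}$ be a flat projective family over a disc, with trivial relative
canonical bundle and a relatively ample line bundle $\mathcal L$. Suppose that
$S_\eps$ is a smooth K3 surface for $\eps\ne0$ and that $S_0$ has only nodes.
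Then as $\eps\to0$ the Ricci-flat K\"ahler forms in $c_1(\mathcal L|_{S_\eps})$
converge smoothly, on compact subsets of the regular part of $S_0$, to the
Ricci-flat orbifold K\"ahler form in $c_1(\mathcal L|_{S_0})$.
\end{thm}

Convergence on the regular part is all that we shall need to check, because of
the next lemma. Arguments of this kind are standard, cf.\ \cite{RuZ}.

\begin{lem}\label{GH}
Let $O$ be a compact connected flat orbifold with singular set of codimension at
least two, and let $N_i$ be closed connected manifolds of the same dimension with
$\Ric\ge0$. Suppose that open sets exhausting the regular part $O^\circ$ embed in
the $N_i$, and that the pulled-back metrics converge to the flat metric uniformly
on compact sets. Then $N_i\to O$ in the Gromov--Hausdorff sense.
\end{lem}

\begin{proof}
Let $U_\eta\subset O$ be the set of points at distance at least $\eta$ from the
singular set. For large $i$ we identify it with its image in $N_i$. As $O^\circ$
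is geodesically convex, $d_{N_i}\le d_O+o(1)$ on $U_\eta$ as $i\to\infty$.

The set $U_\eta\setminus U_{2\eta}$ has volume $O(\eta^2)$. A path in $N_i$ that
starts in $U_{2\eta}$ and leaves $U_\eta$ spends length at least $\eta/2$ in that
set. Apply the segment inequality \cite[Theorem 2.11]{CC} to sets
$B\subset U_{2\eta}$ and $B'\subset N_i$ lying in a ball of fixed radius. It
shows that the pairs in $B\times B'$ joined by a minimising geodesic which leaves
$U_\eta$ have measure $O(\eta)$.

Fix $\delta>0$ and a ball $B\subset O^\circ$. If a point of $N_i$ were at distance
exactly $\delta$ from $U_\eta$, then the $\delta$-ball $B'$ around it would have
volume at least $c(\delta)>0$, by the Bishop--Gromov inequality. This is
impossible for small $\eta$, so $U_\eta$ is $\delta$-dense in $N_i$. Next take
$B,B'$ to be small balls around two points of $O^\circ$. For small $\eta$ some
minimising geodesic between them stays in $U_\eta$. This gives
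$d_O\le d_{N_i}+o(1)$ for each pair of points, and hence uniformly on compact
subsets of $O^\circ$.
\end{proof}

\section{Harmonic 1-forms on the real locus of a resolution}\label{harmsec}

Let $(Y,\omega,\Omega)$ be a compact Calabi--Yau 3-fold with a real structure
$\sigma$. Let $\beta\ne1$ be a holomorphic involution that preserves $\omega$ and
$\Omega$ and commutes with $\sigma$. Its fixed set $C$ is a smooth, totally
geodesic complex curve, which we assume non-empty. Blowing up
$Y/\langle\beta\rangle$ along $C$ gives a smooth 3-fold $X$ with an exceptional
divisor $D$. The form $\Omega$ extends to $X$ without zeros, and $\sigma$ lifts
to $X$. Set
\[
R_+=\Fix\sigma,\qquad R_-=\Fix\sigma\beta,\qquad Z=R_+\cap R_-=C\cap R_+ .
\]
Thus $Z$ is a disjoint union of closed geodesics $Z_j$ in $Y$. The real locus $L$
of $X$ is obtained from $R_+/\langle\beta\rangle$ and $R_-/\langle\beta\rangle$ by
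joining them along each $Z_j$ with a neck modelled on $\RR\times V_\RR$. The main
result of this section is the following.

\begin{thm}\label{persist}
Suppose that $R_\pm$ carry $\beta$-invariant, nowhere-vanishing harmonic 1-forms
$\lambda_\pm$ with $\int_{Z_j}\lambda_+=\int_{Z_j}\lambda_-$ for all $j$. Then for
every sufficiently small $t>0$ there is a Calabi--Yau structure
$(\tom_t,\Omega_t)$ on $X$, with real structure $\sigma$, such that
\begin{enumerate}
\item $(\tom_t,\Omega_t)\to(\omega,\Omega)$ uniformly on compact subsets of
$X\setminus D$ as $t\to0$;
\item $L$ carries a nowhere-vanishing 1-form which is harmonic for the metric
induced by $\tom_t$.
\end{enumerate}
\end{thm}

\begin{rmk}
We do not assume that $\lambda_+$ and $\lambda_-$ agree pointwise on $Z$. This is
important, since in our application they are known only through their cohomology
classes.
\end{rmk}

The Ricci-flat metrics exist by Yau's theorem \cite{Yau}, but we need a
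description of them that is accurate to better than first order near $D$. We
obtain it by gluing in weighted spaces, along the lines of \cite{AP,Don}. We then
show that a suitable harmonic form converges to $\lambda_\pm$ away from the necks,
and finally that it has no zeros on the necks.

\subsection{An approximate metric}

Call holomorphic coordinates $z=(x,\zeta)\in\CC\times\CC^2$ on $Y$ \emph{adapted}
if $\beta(x,\zeta)=(x,-\zeta)$. They identify an open subset of $X$ with an open
subset of $\CC\times V$. Call a function \emph{regular} if in adapted coordinates
it is a smooth function of $x$ and the products $\zeta^a\zeta^b$. Invariant
holomorphic and pluriharmonic functions are regular, so this notion is independent
of the coordinates. Regular functions are smooth on both $Y$ and $X$, and there
are partitions of unity by regular functions.

At each point of $C$ choose an adapted \emph{normal chart}, that is, one in which
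$\omega$ has a $\beta$-invariant potential $K$ equal to $|z|^2$ up to terms of
order four. The usual construction of normal coordinates commutes with $\beta$ and
$\sigma$. We may therefore take these charts to have uniform size and bounds, and
take $\sigma$ to be complex conjugation in the charts centred on $Z$. Let
$\omega^0_t$ be the product of the flat form and the Eguchi--Hanson form on
$\CC\times V$.

The normal bundle of $D$ is the square of the tautological bundle over the
projectivised normal bundle of $C$, so it has a natural Hermitian metric. Extend
this to a $\sigma$-invariant metric on $\mathcal O(D)$, and let $q$ be the norm of
the canonical section. If $h_{a\bar b}(x)$ is the metric on the normal bundle of
$C$ in an adapted chart, then $q/(h_{a\bar b}\zeta^a\bar\zeta^b)$ is smooth on $X$
and equals $1$ on $D$. Define a smooth positive function on $X$ by
\[
\rho=(q^2+t^4)^{1/4}.
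\]

Fix a small $r_0>0$. We write $T=O(w)$ if $\rho^k|\nabla^kT|\le C_kw$ for all $k$,
with constants independent of $t$. On the region $\{|x|\le\rho_0\le r_0\}$ of each
normal chart this is measured with $\omega_t^0$, uniformly over the charts, and
away from $D$ it is measured with $\omega$. After the dilation $z\mapsto Rz$ and
a rescaling of the metric by $R^{-2}$, the part of this region where $\rho_0$ is
comparable to $R$ has uniformly bounded geometry. Taylor's theorem, with $x$ of
weight one and $\zeta^a\zeta^b$ of weight two, therefore gives
\begin{equation}\label{taylor}
F=O(\rho^m)\quad\text{if $F$ is regular and vanishes to order $m$ at $z=0$.}
\end{equation}
In a normal chart $h_{a\bar b}(x)-\delta_{ab}$ vanishes to second order, so in the
same way
\begin{equation}\label{qest}
q=|\zeta|^2\bigl(1+O(\rho^2)\bigr),\qquad \rho=\rho_0\bigl(1+O(\rho^2)\bigr),
\end{equation}
where the factors in brackets are smooth across $D$.

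\begin{lem}\label{elem}
There is a function $e$ on a punctured neighbourhood of $C$ in $Y$, invariant under
$\beta$ and $\sigma$ and with $|\nabla^ke|\le C_kq^{2-k/2}$, such that $K-q-e$ is
regular for every local $\beta$-invariant potential $K$ of $\omega$.
\end{lem}

\begin{proof}
Cover $C$ by finitely many adapted charts with invariant potentials $K_i$. Each
$K_i$ is even in $\zeta$, and its Taylor polynomial of degree two in $\zeta$ is
$h_{a\bar b}\zeta^a\bar\zeta^b$ plus a regular function $K_i'$. So
$e_i=K_i-K_i'-q$ satisfies the stated bounds. The differences $K_i-K_l$ are
pluriharmonic, so $e_i-e_l$ is regular. Take $e=\sum\psi_ie_i$ for a regular
partition of unity $\psi_i$, and average over $\sigma$.
\end{proof}

Let $\chi$ be a cut-off function equal to $1$ on $(-\infty,\frac12]$ and to $0$ on
$[1,\infty)$. Define
\[
\omega_t=\omega+dd^c\Bigl(\chi(q/r_0^2)\bigl(\Phi_t(q)-q\bigr)-\chi(q/t^2)\,e\Bigr).
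\]

\begin{prop}\label{approx}
If $r_0$ and then $t$ are small, $\omega_t$ extends to a K\"ahler form on $X$ with
$\sigma^*\omega_t=-\omega_t$. In each normal chart
$\omega_t=\omega_t^0+O(\rho^2)$. The function $f$ defined by
$\omega_t^3=e^f\,\frac{3i}4\Omega\wedge\bar\Omega$ satisfies $f=O(t^4\rho^{-2})$.
\end{prop}

\begin{proof}
Where $q\le t^2$ we have
\[
\omega_t=dd^c(K-q-e)+dd^c\Phi_t(q)+dd^c\bigl((1-\chi(q/t^2))e\bigr).
\]
All three terms are smooth on $X$. The function $K-q-e-|x|^2$ is regular and
vanishes to order four, so by \eqref{taylor} the first term is
$dd^c|x|^2+O(t^2)$. By \eqref{qest} the second is $dd^c\Phi_t(|\zeta|^2)+O(t^2)$,
and the third is $O(t^2)$. Moreover $\Omega$ is a unit multiple of
$(1+O(\rho^2))\,dx\wedge d\zeta^1\wedge d\zeta^2$ by \eqref{taylor}. As $\rho$ is
comparable to $t$ here, both estimates follow.

Where $t^2\le q\le r_0^2/2$, write $\omega_t=\omega+B$ and
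$\omega_t^0=\omega^0+B^0$, with $\omega^0$ the flat form. Then
\[
\omega-\omega^0=O(\rho^2),\qquad B^0=O(t^4\rho^{-4}),\qquad
B-B^0=O(t^4\rho^{-2}),
\]
the last by \eqref{qest}. So $\omega_t=\omega^0_t+O(\rho^2)$, and
$(\omega+B)^3-\omega^3$ differs by $O(t^4\rho^{-2})$ from
$(\omega^0+B^0)^3-(\omega^0)^3$, which is zero.

Finally, $\omega_t=\omega+O(t^4)$ where $q\ge r_0^2/2$. These estimates imply that
$\omega_t$ is positive, and $\sigma^*\omega_t=-\omega_t$ by construction.
\end{proof}

\subsection{The Ricci-flat metric}

\begin{prop}\label{ricciflat}
For small $t$ there is a Calabi--Yau structure $(\tom_t,\Omega_t)$ on $X$, with
real structure $\sigma$, such that $\Omega_t=(1+O(t^4))\Omega$ and
\[
\rho^k|\nabla^k(\tom_t-\omega_t)|\le Ct^{15/4}\rho^{-2}\le C\rho^{7/4},
\qquad k=0,1,2.
\]
\end{prop}

\begin{proof}
We use the metric $g_t$ of $\omega_t$. Let $\norm v$ be the supremum over $p\in X$
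of $\rho(p)^{7/4}$ times the $C^{2,1/2}$ norm of $v$, taken on a ball of fixed small
radius about $p$ in the metric $\rho(p)^{-2}g_t$. We first show that if
$\int u=0$ then
\begin{equation}\label{sup}
\sup|u|\le C\norm{\Delta u}.
\end{equation}
Suppose $\norm{\Delta u}=1$. The set $\{\rho\le\delta\}$ has volume at most
$C\delta^4$, so $\norm{\Delta u}_{L^2}\le C$. The diameter of $g_t$ is bounded. So
is its Ricci curvature, since $dd^cf=O(t^4\rho^{-4})$. The eigenvalue estimate of
Li and Yau \cite{LY} thus gives $\norm u_{L^2}\le C$. Interior estimates then bound
$u$ on $\{\rho\ge r_1\}$ for any fixed $r_1$. If $r_1$ is small, then
$\Delta\rho^{1/4}\ge\frac14\rho^{-7/4}$ on $\{\rho\le r_1\}$, by \eqref{barV},
\eqref{qest} and Proposition~\ref{approx}. So $\pm u+4\rho^{1/4}$ is subharmonic
there, and \eqref{sup} follows.

Given $v$ with $\int v=0$, let $u_v$ be the solution of $\frac14\Delta u_v=v$ with
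$\int u_v=0$. By \eqref{sup} and Schauder estimates, $dd^cu_v$ is bounded by
$C\rho^{-2}\norm v$ in the rescaled $C^{2,1/2}$ norms. Write
\[
(\omega_t+dd^cu_v)^3=(1+v+Q(v))\,\omega_t^3 .
\]
Here $Q(v)$ has integral zero and consists of terms quadratic and cubic in
$dd^cu_v$. As $\rho\ge t$, for $\norm{v_1},\norm{v_2}\le t^2$ we have
\[
\norm{Q(v_1)-Q(v_2)}\le Ct^{-9/4}\bigl(\norm{v_1}+\norm{v_2}\bigr)\norm{v_1-v_2}.
\]
Choose the constant $c$ so that $F=e^{c-f}-1$ has integral zero. Then $c=O(t^4)$
and $F=O(t^4\rho^{-2})$, so $\norm F\le C't^{15/4}$. For small $t$ the map
$v\mapsto F-Q(v)$ is therefore a contraction of the ball of radius $2C't^{15/4}$
in the functions of integral zero. Its fixed point $v$ is $\sigma$-invariant by
uniqueness, and smooth by elliptic regularity. Take
$\tom_t=\omega_t+dd^cu_v$ and $\Omega_t=e^{c/2}\Omega$.
\end{proof}

This proves part (i) of Theorem~\ref{persist}.

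\subsection{The harmonic form away from the necks}

From now on $L$ has the metric $g$ induced by $\tom_t$. A normal chart centred on
$Z$ identifies part of $L$ with part of $\RR\times V_\RR$. If $g^0$ is the product
metric on the latter, then Propositions \ref{approx} and~\ref{ricciflat} give
\begin{equation}\label{gest}
\rho^k|\nabla^k(g-g^0)|\le C\rho^{7/4},\qquad k=0,1,2.
\end{equation}
These charts cover a fixed neighbourhood of the necks. In particular, the ball of
radius a small multiple of $\rho(p)$ about any $p\in L$ has uniformly bounded
geometry after rescaling.

At a point of $Z$ the involution $\beta$ acts as $-1$ on the normal space to $Z$
in $R_\pm$. Hence $\lambda_\pm$ vanishes on that normal space, and so is non-zero
on the tangent line to $Z$. Since the integrals of $\lambda_+$ and $\lambda_-$
agree, we can orient each $Z_j$ so that both forms are positive on it.

\begin{lem}\label{slem}
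Near each $Z_j$ there is a regular circle-valued function $s$, independent of $t$,
which restricts to arc length on $Z_j$ and satisfies
\[
|ds|\le C,\qquad |\nabla^2s|\le C\rho^{3/4},\qquad|\nabla^3s|\le C\rho^{-1/4}
\qquad\text{on }(L,g).
\]
\end{lem}

\begin{proof}
Let $s'$ be the longitudinal Fermi coordinate of the geodesic $Z_j$ in the surface
$C$. Its Hessian vanishes along $Z_j$. In an adapted chart, with Christoffel
symbols $\Gamma^x_{ab}$, set
\[
s_i=s'(x)+\re\Bigl(\Gamma^x_{ab}(x,0)\,\frac{\partial s'}{\partial x}\,
\zeta^a\zeta^b\Bigr).
\]
The Hessian of $s_i$ on $Y$ vanishes along $Z_j$. For the part tangent to $C$ this
holds because $C$ is totally geodesic, and for the mixed part by parity. The
normal part of type $(2,0)$ vanishes by the choice of the quadratic term, and that
of type $(1,1)$ because the metric is K\"ahler. So the $s_i$ have the same 2-jet
along $Z_j$, and we patch them with a regular partition of unity.

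In a normal chart centred on $Z_j$, the function $s\mp\re x$ is then constant up
to terms of order three, for one choice of sign. By \eqref{taylor} it is a
constant plus $O(\rho^3)$. As $d(\re x)$ is parallel for $g^0$, the bounds follow
from \eqref{gest}.
\end{proof}

On a tubular neighbourhood of $Z_j$ in $R_\pm$ we can write
$\lambda_\pm=a_j\,ds+df_\pm$, with $f_\pm$ smooth and $\beta$-invariant. By
hypothesis the constant $a_j$ is the same for both signs. Let $\eta_t$ be a
logarithmic cut-off function which is $0$ where $q\le t^2$ and $1$ where $q\ge t$.
Since $Z$ has codimension two in $R_\pm$, we can arrange that
$\int_L|d\eta_t|^2\le C/|\log t|$. Define a closed 1-form $\mu_t$ on $L$ to be
$a_j\,ds+d(\eta_tf_\pm)$ near $Z_j$ and $\lambda_\pm$ elsewhere. Then
\begin{equation}\label{mu}
\int_{L\cap\{\rho\le\delta\}}|\mu_t|^2\le C\delta^2+C/|\log t| .
\end{equation}
Let $\lambda_t=\mu_t+dv_t$ be the harmonic form cohomologous to $\mu_t$.

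\begin{prop}\label{bulk}
The norms $\norm{\lambda_t}_{L^2}$ are bounded, and $\lambda_t\to\lambda_\pm$
uniformly on compact subsets of $L\setminus D$ as $t\to0$.
\end{prop}

\begin{proof}
Both $\norm{\lambda_t}_{L^2}$ and $\norm{dv_t}_{L^2}$ are at most
$\norm{\mu_t}_{L^2}$, which is bounded. Every sequence $t\to0$ has a subsequence
along which $dv_t$ converges weakly on compact subsets of $L\setminus D$. The limit
is an exact form $dv$, square-integrable for the orbifold metric. By \eqref{mu},
\[
\norm{dv_t}^2_{L^2}=-\int_L\langle\mu_t,dv_t\rangle\longrightarrow
-\int_{L\setminus D}\langle\lambda_\pm,dv\rangle .
\]
The right-hand side is zero. Indeed, by truncation we may assume that $v$ is
bounded. Then $\int\langle\lambda_\pm,d(\eta_\delta v)\rangle=0$ because
$\lambda_\pm$ is coclosed, and $d\eta_\delta\to0$ in $L^2$ as $\delta\to0$.

Thus $\lambda_t\to\lambda_\pm$ locally in $L^2$. Interior elliptic estimates
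improve this to locally uniform convergence.
\end{proof}

\subsection{The harmonic form on the necks}

Interior estimates on balls of radius comparable to $\rho$, together with the $L^2$
bound in Proposition~\ref{bulk}, give
\[
|\lambda_t|\le C\rho^{-3/2},\qquad|\nabla\lambda_t|\le C\rho^{-5/2}.
\]
Consider the function $w=\langle\lambda_t,ds\rangle$ on the necks. The Bochner
formula gives $\Delta\lambda_t=\Ric(\lambda_t)$ and
$\Delta\,ds=d\Delta s+\Ric(ds)$. Using the second identity to eliminate the
curvature, we find
\[
\Delta w=2\langle\nabla\lambda_t,\nabla^2s\rangle
+\langle\lambda_t,\,2\Delta\,ds-d\Delta s\rangle .
\]
Lemma~\ref{slem} now shows that $|\Delta w|\le C\rho^{-7/4}$. On the other hand,
$\Delta\rho^{1/4}\ge\frac1{32}\rho^{-7/4}$ wherever $\rho$ is small, by
\eqref{barR}, \eqref{qest} and \eqref{gest}. Hence there are constants $A,r_1>0$,
independent of $t$, such that $w-A\rho^{1/4}$ is superharmonic on
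$L\cap\{\rho\le r_1\}$.

Choose $c_0>0$ with $\langle\lambda_\pm,ds\rangle\ge4c_0$ on $Z$. Decrease $r_1$
until $Ar_1^{1/4}\le c_0$ and $\langle\lambda_\pm,ds\rangle\ge3c_0$ on
$R_\pm\cap\{q\le r_1^2\}$. For small $t$, Proposition~\ref{bulk} gives $w\ge2c_0$
where $\rho=r_1$. By the maximum principle,
\[
w\ge 2c_0-Ar_1^{1/4}\ge c_0\qquad\text{on }L\cap\{\rho\le r_1\}.
\]
So $\lambda_t$ has no zeros there. For small $t$ it has none on
$L\cap\{\rho\ge r_1\}$ either, again by Proposition~\ref{bulk}. The proof of
Theorem~\ref{persist} is complete.

\section{Desingularising the flat orbifold}\label{exsec}

\subsection{The orbifold and the main theorem}

Let $T^7=\prod_{j=1}^7\RR/\ell_j\ZZ$, for any $\ell_j>0$, with the $G_2$-structure
$\varphi_0$. In the complex coordinates $z_1=x_2+ix_3$, $z_2=x_4+ix_5$ and
$z_3=x_6+ix_7$ we have $T^7=S^1\times E_1\times E_2\times E_3$, where the $E_j$ are
rectangular elliptic curves, and $\varphi_0$ has the form \eqref{product}. The
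diagonal matrices in $G_2$ form a group $\Gamma\cong\ZZ_2^3$, generated by
\begin{align*}
\alpha(x_1,z_1,z_2,z_3)&=(x_1,z_1,-z_2,-z_3),\\
\beta(x_1,z_1,z_2,z_3)&=(x_1,-z_1,z_2,-z_3),\\
\gamma(x_1,z_1,z_2,z_3)&=(-x_1,\bar z_1,\bar z_2,\bar z_3).
\end{align*}
The 128 points of order at most two are fixed by all of $\Gamma$. Put
$O=T^7/\Gamma$.

\begin{thm}\label{main}
Let $m=2$ or $4$. There is a sequence of compact simply-connected 7-manifolds $N_i$
with
\[
b^2(N_i)=2,\qquad b^3(N_i)=69+8m,
\]
and torsion-free $G_2$-structures $\varphi_i$ on $N_i$ with holonomy $G_2$, such
that
\begin{enumerate}
\item there are embeddings in $N_i$ of open sets exhausting the regular part of
$O$, under which $\varphi_i$ converges to $\varphi_0$ uniformly on compact sets;
\item $N_i$ converges to $O$ in the Gromov--Hausdorff sense.
\end{enumerate}
\end{thm}

\begin{cor}
The cone $\RR^7/\ZZ_2^3$, which splits off no line, occurs as a tangent cone of a
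non-collapsed limit of compact manifolds with holonomy $G_2$.
\end{cor}

We construct the manifolds in the rest of this section. Their fundamental groups
and Betti numbers are found in \S\ref{topsec}.

\subsection{Smoothing the Kummer surface}

Each $E_j$ is a double cover $w_j^2=p_j(y_j)$ of $\CP^1$. Since $E_j$ is
rectangular, we can take $p_j$ to be a real quartic form with four distinct real
roots. We choose its sign so that $z_j\mapsto\bar z_j$ is complex conjugation of
$(y_j,w_j)$. The quotient $S_0=(E_2\times E_3)/\langle\alpha\rangle$ is then the
double cover $w^2=p_2p_3$ of $\CP^1\times\CP^1$. On it $\beta$ acts as the covering
involution $\iota$, and $\gamma$ acts as complex conjugation $\sigma$.

The values of a real quartic form at four points can be prescribed freely. So we
can find real quartic forms $\tilde p_2,\tilde p_3$, coprime to $p_2,p_3$
respectively, such that the rational maps
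\[
\phi_2=\tilde p_2/p_2,\qquad\phi_3=p_3/\tilde p_3
\]
restrict to maps $\RP^1\to\RP^1$ of degrees $m$ and $4$. Indeed, these degrees are
the signed counts of the roots of $p_2$ and $p_3$. Define
\[
P_\eps=p_2(y_2)p_3(y_3)+\eps\,\tilde p_2(y_2)\tilde p_3(y_3),
\qquad S_\eps=\{w^2=P_\eps\}.
\]
For real $\eps$ the involutions $\iota$ and $\sigma$ act on $S_\eps$.

\begin{lem}\label{ovals}
For small $\eps\ne0$ the curve $P_\eps=0$ is smooth, so that $S_\eps$ is a K3
surface. For small $\eps>0$ the real part of this curve consists of $m$ parallel
essential circles in the torus $\RP^1\times\RP^1$.
\end{lem}

\begin{proof}
The curve is the fibre product $\phi_3(y_3)=-\eps\phi_2(y_2)$. The map $\phi_3$ has
degree four both on $\CP^1$ and on $\RP^1$. So every real value has four distinct
real preimages, and the critical values of $\phi_3$ lie in $\CC\setminus\RR$. The
critical values of $\phi_2$ are finite, because $p_2$ has simple roots. Hence
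$\phi_3$ and $-\eps\phi_2$ have no common critical value when $\eps\neq0$ is small,
and the fibre product is smooth.

The real part is the pull-back of a connected four-sheeted covering of $\RP^1$ by
a map of degree $\pm m$. It therefore has $m$ components, each of which covers the
first factor. Disjoint essential circles in a torus are parallel.
\end{proof}

The sign of $P_\eps$ is well defined on $\RP^1\times\RP^1$, and the sets
$\{\pm P_\eps\ge0\}$ are unions of annuli. Their doubles are
\[
\Sigma_+=\Fix\sigma,\qquad\Sigma_-=\Fix\sigma\iota .
\]
Thus \emph{both $\Sigma_+$ and $\Sigma_-$ are unions of tori}.

Let $H_2,H_3\in H^2(S_\eps)$ be the pull-backs of the hyperplane classes, and let
$A_j$ be the area of $E_j$. Give $S_\eps$ the Ricci-flat K\"ahler form in the class
$\frac12(A_2H_2+A_3H_3)$. By uniqueness it is preserved by $\iota$ and reversed by
$\sigma$. For $\eps=0$ it is the flat orbifold form. The Poincar\'e residue gives
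a holomorphic 2-form on $S_\eps$ which depends smoothly on $\eps$, is reversed by
$\iota$, and is conjugated by $\sigma$. We normalise it by a real constant, so that
its wedge product with $dz_1$ gives a Calabi--Yau structure on
\[
Y_\eps=E_1\times S_\eps
\]
with the product metric, equal to the standard one when $\eps=0$. The involutions
$\beta=(-1,\iota)$ and $\sigma$, the latter acting by conjugation on both factors,
are then as in \S\ref{harmsec}.

\begin{prop}\label{hyp}
For small $\eps>0$, the 3-fold $Y_\eps$ satisfies the hypothesis of
Theorem~\ref{persist}.
\end{prop}

\begin{proof}
Orient the $m$ circles of Lemma~\ref{ovals} so that they are homologous, and choose
a class in $H^1(\RP^1\times\RP^1,\RR)$ with period $1$ on them. Let $\kappa_\pm$ be
the harmonic representative of its pull-back to $\Sigma_\pm$. This form is
$\iota$-invariant, since its class is invariant and $\iota$ is an isometry. On each
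component of $\Sigma_\pm$ it is the real part of a non-zero holomorphic 1-form on a
Riemann surface of genus one. So it has no zeros, whatever the induced metric may
be.

Now $R_\pm$ is the Riemannian product of $\Sigma_\pm$ and the pair of circles
$\{\bar z_1=\pm z_1\}\subset E_1$. Let $\lambda_\pm$ be the pull-back of
$\kappa_\pm$. It is harmonic, $\beta$-invariant and nowhere zero. Each component of
$Z$ is the product of a point of order at most two in $E_1$ and one of the $m$
circles. Both $\lambda_+$ and $\lambda_-$ have integral $1$ over it.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $X_\eps$ be the blow-up of $Y_\eps/\langle\beta\rangle$, with real locus $L$.
By Proposition~\ref{hyp} and Theorem~\ref{persist}, for small $t$ it has a
Calabi--Yau structure for which $L$ carries a nowhere-vanishing harmonic 1-form.
Give $M=S^1\times X_\eps$ the $G_2$-structure \eqref{product}, the circle having
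length $\ell_1$. The involution $\gamma=(-1,\sigma)$ fixes two copies of $L$, so
Theorem~\ref{JKthm} produces a resolution $N$ of $M/\langle\gamma\rangle$ with
torsion-free $G_2$-structures. Proposition~\ref{top} below shows that $N$ is
simply-connected, so that the holonomy is $G_2$, and that it has the stated Betti
numbers.

To prove (i), fix a compact subset of the regular part of $O$ and a number
$\delta>0$. Suppose first that $A_2/A_3$ is rational, so that our K\"ahler class is
a multiple of an ample class. The family $S_\eps$ has trivial relative canonical
bundle, and Theorem~\ref{RZthm} applies. Averaging a lift of
$\partial/\partial\eps$ over $\iota$ and $\sigma$ gives equivariant embeddings in
$S_\eps$ of compact subsets of the regular part of $S_0$. Under these the K\"ahler
forms converge to the flat one, and hence so do the normalised holomorphic forms.
For small $\eps$ our compact set therefore embeds in the regular part of
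$(S^1\times Y_\eps)/\langle\beta,\gamma\rangle$, with the $G_2$-structure within
$\delta$ of $\varphi_0$.

Keeping $\eps$ fixed, choose $t$ so small that passing to $M/\langle\gamma\rangle$
changes the $G_2$-structure on this set by less than $\delta$. This is possible by
Theorem~\ref{persist}(i). Keeping $t$ fixed, choose the structure on $N$ in
Theorem~\ref{JKthm} so that it changes again by less than $\delta$. If $A_2/A_3$ is
irrational, we begin by rescaling $E_3$ by a factor close to $1$ which makes the
ratio rational.

Letting the compact set grow and $\delta$ tend to zero proves (i). Part (ii)
follows from Lemma~\ref{GH}. \qed

\section{Topology of the examples}\label{topsec}

\begin{prop}\label{top}
The real locus $L$ is diffeomorphic to the product of a circle and a closed
oriented surface of genus $2m+1$. The manifold $N$ is simply-connected, with
$b^2(N)=2$ and $b^3(N)=69+8m$.
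\end{prop}

\begin{proof}
The quotient $Y_\eps/\langle\beta\rangle$ is the double cover $W^2=p_1P_\eps$ of
$(\CP^1)^3$. Here $W$ takes values in $\mathcal O(2,2,2)$, whose real part is a
trivial line bundle. By Lemma~\ref{ovals} there are angular coordinates
$(\xi,\vartheta)$ on $\RP^1\times\RP^1$ in which $P_\eps$ is a positive multiple of
a function $P(\xi)$ with $m$ simple zeros. Absorbing the positive factor in $W$, we
see that $L\cong\Sigma\times S^1$, where $\Sigma$ is the real blow-up of the surface
$W^2=p_1(y_1)P(\xi)$ at its nodes.

The function $p_1P$ divides the $(y_1,\xi)$-torus into a chequerboard of $4m$
rectangles. Over each of the $2m$ positive rectangles lies a sphere. At each of the
$4m$ vertices the blow-up joins the spheres over two diagonally adjacent rectangles
by a neck. So $\Sigma$ is connected, with Euler characteristic $4m-8m=-4m$. It is
orientable because $L$ is. Hence it has genus $2m+1$, and $b^1(L)=4m+3$.

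The space $Y_\eps/\langle\beta\rangle$ is the quotient of $\CC\times S_\eps$ by a
group generated by elements with fixed points. It is therefore simply-connected
\cite{Arm}, and so is $X_\eps$. The same argument applied to $\RR\times X_\eps$
shows that $M/\langle\gamma\rangle$ is simply-connected. By Theorem~\ref{JKthm}, so
is $N$.

The curve $P_\eps=0$ has genus $9$, and $C$ consists of four copies of it. The
eigenspaces of $\iota$ on $H^2(S_\eps)$ with eigenvalues $1$ and $-1$ have
dimensions $2$ and $20$. Thus
\[
b^2(X_\eps)=1+2+4=7,\qquad b^3(X_\eps)=2\cdot20+4\cdot18=112 .
\]
The group $H^2(X_\eps,\RR)$ is spanned by the classes of real divisors, so $\sigma$
acts on it as $-1$. On $H^3(X_\eps,\RR)$ it reverses the intersection form, so its
invariant subspace has dimension $56$. Hence $b^2(M/\langle\gamma\rangle)=0$ and
$b^3(M/\langle\gamma\rangle)=56+7=63$. The fixed set of $\gamma$ is two copies of
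$L$, and Theorem~\ref{JKthm} gives
\[
b^2(N)=2,\qquad b^3(N)=63+2(4m+3)=69+8m. \qedhere
\]
\end{proof}

In particular, the two values of $m$ give desingularisations of the same flat
orbifold which are not homotopy equivalent.

\begin{rmk}
The proof of Proposition~\ref{hyp} does not require $S_\eps$ to be close to a
Kummer surface. It applies to the double cover of $\CP^1\times\CP^1$ branched along
any smooth real curve of bidegree $(4,4)$ whose real part is a non-empty union of
essential circles, with any K\"ahler class pulled back from $\CP^1\times\CP^1$.
\end{rmk}

\begin{rmk}
Each of our three scales is chosen small in terms of the preceding one, and we do
not estimate their ratios. The construction therefore does not produce a smooth
complete $G_2$-manifold with tangent cone $\RR^7/\ZZ_2^3$ at infinity. We do not
know whether such a manifold exists.
\end{rmk}

\end{document}
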